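\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}

\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title{Characters on Full Groups of Minimal and Recurrent Pseudogroups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let an arbitrary group, or pseudogroup, act minimally on the Cantor set. We prove that the non-regular indecomposable characters on its alternating full group are exactly the finite products of extremal tracial states of the groupoid algebra. We also classify the characters on every group between the alternating and the topological full group. In particular, we prove the classification conjectured by Dudko and Medynets for almost finite systems. The result extends to non-minimal systems with recurrent orbits, under a condition on germs that holds for all free actions. There infinite products and factors of Poisson type appear.
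\end{abstract}

\section{Introduction.}
Let $X$ be a locally compact totally disconnected Hausdorff space. A {\it pseudogroup} $\G$ is a family of homeomorphisms between compact open subsets of $X$ which contains their identity maps and is closed under composition, inversion, and unions $v\sqcup w$ of maps with disjoint domains and disjoint ranges. Every group action on $X$ generates a pseudogroup. We make no countability assumptions. The {\it full group} $F$ consists of the compactly supported homeomorphisms of $X$ whose restrictions to compact open sets belong to $\G$. Here $\supp g$ is the closure of $X\setminus\Fix(g)$.

A {\it tower} of height $m$ is a family of disjoint nonempty compact open sets $C_1,\ldots,C_m$, its {\it levels}, together with maps $C_1\to C_j$ from $\G$, the first being the identity. Permuting the levels gives an embedding $\Sym(m)\to F$. A {\it $3$-cycle} is a cyclic permutation of the levels of a tower of height $3$. For open $V\subset X$ let $A_V$ be the group generated by the $3$-cycles supported in $V$. Then $A=A_X$ is the {\it alternating full group} of Nekrashevych \cite{Nek}. Throughout, $H$ is any group with
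$$A\subset H\subset F,\qquad\text{and}\qquad H_V=\{g\in H:\supp g\subset V\}.$$
Our aim is to describe the indecomposable characters on $H$.

For the group $S(2^\infty)$, which is dense in the full group of the odometer, Dudko \cite{Dud} showed that they are the functions $\mu(\Fix(g))^k$, $k\in\mathbb{Z}_+\cup\{\infty\}$. Dudko and Medynets treated simple full groups of Bratteli diagrams with finitely many ergodic measures in \cite{DM13}, and Higman--Thompson groups in \cite{DM14}. The closest earlier result is their recent paper \cite{DM26}, which covers the topological and AF full groups of all minimal $\mathbb{Z}$-systems and their commutator subgroups. There the non-regular indecomposable characters are $\omega(g)\prod_{i=1}^k\mu_i(\Fix(g))$, with $\mu_i$ ergodic and $\omega$ a homomorphism to the circle. Their proof uses the comparison property and the structure of $\mathbb{Z}$-systems, and they conjecture the same classification for minimal almost finite systems. We need neither comparison, nor amenability, nor freeness.

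The projections of Section 3 come from \cite{Dud,DM13,DM26}. We use them to attach a random closed set to a character, in analogy with the work of Zheng \cite{Zh} on invariant random subgroups and of Matte Bon \cite{MB} on confined subgroups. Lemma \ref{key} is a counterpart for characters of the double commutator lemma of \cite{Zh}. The limit passage in Section 5 follows the asymptotic method of Vershik and Kerov \cite{VK}. Products of traces occur as characters of unitary groups in Enomoto and Izumi \cite{EI}. Characters of exponential type occur there and in Thomas \cite{Th}.

We now fix the terminology.
\begin{Def}
A {\it character} on a group is a positive definite central function $\chi$ with $\chi(e)=1$. It is {\it indecomposable} if it is an extreme point of the set of characters. Equivalently, its GNS representation generates a factor. The {\it regular} character is the indicator of $\{e\}$.
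\end{Def}

\begin{Def}
For open $V\subset X$ let $\C_V$ be the complex $*$-algebra spanned by the maps $v\in\G$ with domain and range in $V$. The product is composition, $v^*=v^{-1}$, and the linear relations are $v\sqcup w=v+w$. A compact open set is identified with its identity map. A {\it trace} is a linear functional $t$ on $\C_V$ with $t(x^*x)\geqslant0$ and $t(xy)=t(yx)$. Put $\|t\|=\sup t(K)$, over compact open $K\subset V$. The trace is {\it bounded} if $\|t\|<\infty$, and a {\it tracial state} if $\|t\|=1$.
\end{Def}
This is the usual convolution algebra of the groupoid of germs over $V$, but we use only the presentation above. If $\supp g\subset K\subset V$, then $1-g=K-g|_K$ is an element of $\C_V$ independent of $K$. When $\|t\|\leqslant1$ we extend $t$ to the unitization by $t(1)=1$, so that $t(g)=1-t(1-g)$.

\begin{Th}\label{minimal}
Let $X$ be infinite and compact, and let every orbit of $\G$ be dense. The indecomposable characters on $H$ are exactly the regular character and the functions
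$$\chi(g)=\theta(gA)\,t_1(g)\cdots t_k(g),\qquad k\geqslant0,$$
where $\theta$ is an indecomposable character on $H/A$ and $t_1,\ldots,t_k$ are extremal tracial states on $\C_X$. The character determines $\theta$, and determines the $t_i$ up to order.
\end{Th}

\begin{Co}\label{measures}
Suppose also that $\mu(\partial\Fix(v))=0$ for every $v\in\G$ and every invariant Radon probability measure $\mu$. This holds for all free actions. Then the non-regular indecomposable characters on $H$ are the functions
$$\theta(gA)\prod_{i=1}^k\mu_i(\Fix(g)),$$
with $\theta$ as above and $\mu_i$ ergodic (that is, extreme) invariant probability measures. In particular, the classification conjectured in \cite{DM26} holds for all minimal almost finite systems.
\end{Co}

\begin{Co}\label{examples}
Regard the following groups as discrete groups.
\begin{itemize}
\item[1)] Let $R$ be an ergodic countable Borel equivalence relation preserving a nonatomic standard probability measure $\mu$. The indecomposable characters on its measurable full group $[R]$ are the regular character and $\mu(\Fix(g))^k$, $k\in\mathbb{Z}_+$.
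\item[2)] The indecomposable characters on the group of all interval exchanges of $[0,1)$ are the regular character and $\omega(g)\,\mathrm{Leb}(\Fix(g))^k$, where $k\in\mathbb{Z}_+$ and $\omega$ is a homomorphism to the circle.
\end{itemize}
\end{Co}

Theorem \ref{minimal} is a special case of a result requiring neither minimality nor compactness. Consider two conditions.
\begin{itemize}
\item[(R)] An open set that meets an orbit meets it in infinitely many points.
\item[(E)] If $g\in H$ fixes every point of a closed invariant set $Y$, then $g$ is the identity on a neighborhood of $Y$.
\end{itemize}
Both hold in the setting of Theorem \ref{minimal}. Condition (E) also holds for free actions and for all Bratteli diagrams.

\begin{Def}
A {\it system} on an open invariant set $U$ consists of traces $\psi$ and $t_i$, $i\in I$, on $\C_U$, such that $0<\|t_i\|\leqslant1$ and $\sum_it_i(K)<\infty$ for all compact open $K\subset U$. The set $I$ may be empty or infinite. The {\it total trace} is $\Psi=\psi+\sum_it_i$. The system is {\it admissible} if each $t_i$ is an extremal tracial state and $\psi$ dominates no nonzero bounded trace.
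\end{Def}

\begin{Th}\label{main}
Assume {\rm(R)} and {\rm(E)}. The indecomposable characters on $H$ are exactly the functions
\begin{equation}\label{formula}
\chi(g)=\begin{cases}\theta(g)\,e^{-\psi(1-g)}\prod_{i\in I}t_i(g),&g\in H_U,\\ 0,&g\notin H_U.\end{cases}
\end{equation}
Here $U$ is an open invariant set, $(\psi,(t_i))$ is an admissible system on $U$, and $\theta$ is an extreme point of the set of characters on $H_U$ that equal $1$ on $A_U$ and are invariant under conjugation by $H$. These data are determined by $\chi$, up to the order of the $t_i$.
\end{Th}

The exponential factor occurs even for compact $X$. Take the Bratteli diagram with two vertices $p,q$ on each level, three edges $p\to p$, two edges $p\to q$ and two edges $q\to q$. Let $U$ be the set of paths visiting $q$. Up to a scalar, $U$ has one invariant Radon measure $\mu$. It gives mass $2^{-n}$ to a cylinder ending at $q$ on level $n$, and it is infinite. So for each $c>0$ the function $e^{-c\mu(\supp g)}$ on $H_U$, extended by zero, is an indecomposable character.

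Condition (R) cannot be omitted. For $X=\mathbb{N}$ and $F=S(\infty)$, formula (\ref{formula}) misses most of Thoma's characters \cite{Thoma}. We do not classify the characters when (R) or (E) fails. Both conditions are assumed from now on.

\section{Construction of the characters.}
The letters $B,C,D,K,L$ denote compact open sets, and partitions are finite partitions into such sets. A tower can be {\it cut} along a partition of one of its levels. This writes a $3$-cycle as a product of commuting $3$-cycles. A {\it castle} on $K$ is a finite family of towers whose levels partition $K$. Its {\it height} is the least of the heights $m_j$ of its towers, and its {\it group} is $\prod_j\Alt(m_j)\subset A_K$. The following facts are proved in the appendix.

\begin{Lm}\label{comb}
Let $V\subset X$ be open and $Q\subset V$ be finite.
\begin{itemize}
\item[1)] Every nonempty compact open set carries castles of arbitrarily large height.
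\item[2)] Every finite-dimensional unitary representation of $A_V$ is trivial.
\item[3)] If $v\in\G$, $Q\subset\dom v$ and $vQ\subset V$, then some $a\in A_V$ agrees with $v$ near $Q$.
\item[4)] If $a\in A_V$ is the identity near $Q$, then $a\in A_{V\setminus Q}$.
\end{itemize}
\end{Lm}

Fix an open invariant set $U$. For $K\subset U$ let $S_K$ be the inverse semigroup of partial maps $v\sqcup\mathrm{id}_{X\setminus K}$, where $v\in\G$ has domain and range in $K$. Put $S_U=\bigcup_KS_K$. This semigroup contains $H_U$ and the idempotents $B^c=\mathrm{id}_{X\setminus B}$, $B\subset U$, and $H$ acts on it by conjugation. The map $s\mapsto s|_K+(1-K)$ is a $*$-homomorphism from $S_U$ to the unitization of $\C_U$, and we suppress it from the notation. Characters on $S_U$ are defined as for groups.

Let $t$ be a trace and $v\in\G$. The Cauchy--Schwarz inequality gives $|t(v)|\leqslant t(\dom v)$. Also $t(v)=0$ if the domain and range of $v$ are disjoint. For $s\in S_K$ we have $|t(1-s)|\leqslant2t(K)$ and $\operatorname{Re}t(1-s)\geqslant0$, and $|t(s)|\leqslant1$ if $\|t\|\leqslant1$. So every system defines a function
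\begin{equation}\label{Phi}
\Phi(s)=e^{-\psi(1-s)}\prod_{i\in I}t_i(s),\qquad s\in S_U.
\end{equation}
All factors have modulus at most $1$. Telescoping the product gives
\begin{gather}
|\Phi(s)-\Phi(s')|\leqslant|\psi(s-s')|+\sum_i|t_i(s-s')|,\label{lip}\\
\Phi(s)=1-\Psi(1-s)+O(\Psi(K)^2)\quad\text{for }s\in S_K,\label{taylor}
\end{gather}
with an absolute implied constant.

Let $L^2(t)$ be the completion of $\C_U$ for the inner product $t(y^*x)$. We use the standard theory of Hilbert algebras. The left multiplications generate a von Neumann algebra on which $t$ extends to a faithful normal semifinite trace, and its commutant is generated by the right multiplications. Every trace dominated by $t$ has the form $t(z\,\cdot)$ for a unique central $z$, $0\leqslant z\leqslant1$.

\begin{Prop}\label{system}
The function $\Phi$ is an $H$-invariant character on $S_U$, and it determines $\Psi$. An admissible system is determined by $\Psi$.
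\end{Prop}
\begin{proof}
Each $t_i$ is a character on $S_U$. So is the exponential factor, by the Schur product theorem and the identity
\begin{equation}\label{cocycle}
r^*s-1=(r-1)^*(s-1)+(s-1)+(r-1)^*.
\end{equation}
For $s\in S_K$ and $h\in H$ we have $1-hsh^{-1}=v(1-s)v^*$ with $v=h|_K$. This gives invariance.

Let $v\in\G$ have domain and range in $K$. Take a castle on $K$ of height $m$. Its levels $C$ satisfy $\Psi(C)\leqslant\Psi(K)/m$. Put $s_C=CvC\sqcup C^c$. By (\ref{taylor}),
$$\sum_C\bigl(\Phi(s_C)-\Phi(C^c)\bigr)=\sum_C\Psi(CvC)+O\Bigl(\sum_C\Psi(C)^2\Bigr)=\Psi(v)+O\bigl(\Psi(K)^2/m\bigr).$$
Thus $\Phi$ determines $\Psi$.

Let the system be admissible, let $t$ be an extremal tracial state, and suppose $ct\leqslant\Psi$. Multiplying central densities with respect to $\Psi$, we write $ct=\psi'+\sum t_i'$ with $\psi'\leqslant\psi$ and $t_i'\leqslant t_i$. Since $\psi'$ is bounded, it is zero. Each $t_i'$ is a multiple of both $t$ and $t_i$. Hence the largest possible $c$ is the number of indices with $t_i=t$. So $\Psi$ determines the $t_i$, and then $\psi$.
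\end{proof}

\begin{Prop}\label{indec}
For an admissible system, the restriction of $\Phi$ to $A_U$ is indecomposable.
\end{Prop}
\begin{proof}
Let $t$ be a trace, and let $\eta\in L^2(t)$ satisfy $a\eta=\eta a$ for all $a\in A_U$. The average of the group of a castle on $B\subset U$ of height $m\geqslant3$ equals $1-B+p$, where $p$ is a projection with $t(p)\leqslant t(B)/m$. As $m\to\infty$, left and right multiplication by $p$ tend strongly to zero. Hence $B\eta=\eta B$. By Lemma \ref{comb}(3) the elements $aB$ span $\C_U$, so $\eta$ is a central vector.

If $t=t_i$, the von Neumann algebra is a finite factor, and $\eta\in\mathbb{C}1$. If $t=\psi$, then $\eta=0$. Otherwise a spectral projection $z\neq0$ of $|\eta|$ would be central with $\psi(z)<\infty$, and $\psi(z\,\cdot)$ would be a nonzero bounded trace below $\psi$.

Now let $(\pi,\xi)$ be the GNS representation of $\Phi|_{A_U}$ with its cyclic vector. Consider the symmetric Fock space over $L^2(\psi)$, with the exponential vectors $\mathrm{Exp}(\eta)=\bigoplus_n\eta^{\otimes n}/\sqrt{n!}$. By (\ref{cocycle}), the rule
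$$\pi(g)\xi\longmapsto e^{-\psi(1-g)}\,\mathrm{Exp}(g-1)\otimes\bigotimes_{i\in I}g$$
defines an isometry into $\mathrm{Fock}(L^2(\psi))\otimes\bigotimes_i(L^2(t_i),1)$. It intertwines the actions of $A_U$ by conjugation.

The orthogonal complement of the vacuum is a direct sum of subrepresentations of finite tensor products of the spaces $L^2(\psi)$ and $L^2(t_i)\ominus\mathbb{C}1$. These spaces have no invariant vectors. By Lemma \ref{comb}(2) they have no finite-dimensional subrepresentations, so their tensor products have no invariant vectors either. Thus the only conjugation-invariant vectors in the GNS space are the multiples of $\xi$. If $z$ is central in $\pi(A_U)''$, then $z\xi$ is such a vector, so $z$ is a scalar.
\end{proof}

\section{Projections and a random closed set.}
Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tr$, and let $\pi$ be a unitary representation of $H$ in $M$. For a subgroup $\Lambda\subset H$ let $P_\Lambda\in\pi(\Lambda)''$ be the projection onto the $\Lambda$-fixed vectors. Put
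$$N_V=\pi(A_V)'',\qquad P(B)=P_{A_B}.$$
Then $P(B)$ is central in $N_B$ and $\pi(h)P(B)\pi(h)^*=P(hB)$. The algebras $N_B$ and $N_C$ commute when $B\cap C=\emptyset$.

\begin{Lm}\label{key}
Let $g\in H$ satisfy $gB\cap B=\emptyset$, and let $x\in M$ commute with $N_B$. Then $\tr\bigl(\pi(g)(1-P(B))x\bigr)=0$.
\end{Lm}
\begin{proof}
Put $q=1-P(B)$ and $u=\pi(g)$. Suppose $N_Bq$ has a nonzero summand of type $I_d$. Evaluation at the points of the spectrum of its center gives $d$-dimensional representations of $A_B$. These are trivial by Lemma \ref{comb}(2), so $A_B$ acts trivially on the summand. This contradicts the definition of $q$. Hence $N_Bq$ is zero or of type $II_1$.

For each $n$ choose matrix units $e_{ij}\in N_Bq$, $1\leqslant i,j\leqslant n$, with $\sum e_{ii}=q$. The matrix units $f_{ij}=ue_{ij}u^*\in N_{gB}$ commute with them. Therefore $w=\sum_{i,j}e_{ij}f_{ji}$ satisfies $w^*w=q\,uqu^*$, and $\|w\|\leqslant1$. Finally,
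$$n\tr(uqx)=\sum_{i,j}\tr(e_{ij}\,ux\,e_{ji})=\tr(wux).$$
So $|\tr(uqx)|\leqslant\|x\|/n$ for all $n$.
\end{proof}

\begin{Prop}\label{union}
For all $B,C$ one has $P(B)P(C)=P(B\cup C)$.
\end{Prop}
\begin{proof}
We start with an estimate for finite groups. Let $a,b\geqslant m\geqslant3$. The representation of $\Sym(a+b)$ induced from the trivial representation of $\Alt(a)\times\Alt(b)$ is a sum of four multiplicity-free representations, by Pieri's rule. So an irreducible representation of $\Alt(a+b)$ has at most four independent vectors fixed by $\Alt(a)\times\Alt(b)$. If it is nontrivial, its dimension is at least $a+b-1$.

Now suppose that $\Lambda=\prod_j\Alt(a_j)\times\Alt(b_j)$ and $\Delta=\prod_j\Alt(a_j+b_j)$ are subgroups of $H$, with $\Lambda\subset\Delta$ in the standard way and $a_j,b_j\geqslant m$. On $\Delta$ the function $\tr\circ\pi$ is a convex combination of normalized irreducible characters. Hence
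\begin{equation}\label{finite}
\tr(P_\Lambda-P_\Delta)\leqslant\frac4{2m-1}.
\end{equation}

Let $\gamma$ be a $3$-cycle with levels $B_1,B_2,B_3$, and put $p=P(B_1)P(B_2)P(B_3)$. Take a castle on $B_1$ with heights $m_j\geqslant m$ and transport it by $\gamma$ to $B_2$ and $B_3$. We get a castle on $\supp\gamma$ whose group $\Delta=\prod\Alt(3m_j)$ contains $\gamma$. Its subgroup $\Lambda=\prod\Alt(m_j)^3$ satisfies $p\leqslant P_\Lambda$. Two applications of (\ref{finite}) give $\tr(P_\Lambda-P_\Delta)\leqslant8/(2m-1)$. Therefore
$$\|(\pi(\gamma)-1)p\|_2^2\leqslant4\|(1-P_\Delta)p\|_2^2\leqslant\frac{32}{2m-1}.$$
Letting $m\to\infty$, we get $\pi(\gamma)p=p$.

Let $K$ be partitioned into cells $K_j$. The group $A_K$ is generated by $3$-cycles each of whose levels lies in a single cell. By the above, each of them fixes $\prod_jP(K_j)$. So $\prod_jP(K_j)\leqslant P(K)$, and the opposite inequality is clear. Apply this to $B$, $C$ and $B\cup C$, with the cells $B\setminus C$, $B\cap C$, $C\setminus B$.
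\end{proof}

Give the set of closed subsets $Z\subset X$ the compact topology in which the sets $\{Z\cap B=\emptyset\}$ and their complements form a subbase. By Proposition \ref{union} the projections $P(B)$ commute. A multiplicative functional on the $C^*$-algebra they generate takes the value $1$ exactly on those $P(B)$ for which $B$ misses a certain closed set. The spectral theorem thus gives a regular projection-valued measure $\E\mapsto[\E]\in M$ on the space of closed sets, with
$$[Z\cap B=\emptyset]=P(B),\qquad\pi(h)[\E]\pi(h)^*=[h\E].$$
We regard $Z$ as a random closed set with law $\tr[\,\cdot\,]$. By regularity, the projection of any union of open events is the supremum of their projections. For instance, $[\,|Z\cap K|\geqslant n]$ is the increasing limit, over the partitions of $K$, of the events that $Z$ meets at least $n$ cells.

\begin{Lm}\label{locfin}
If every orbit meeting $K$ meets $B$, then $P(B)\,[\,|Z\cap K|=\infty]=0$.
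\end{Lm}
\begin{proof}
By (R) and compactness, $K\setminus B$ is covered by finitely many sets $C$, disjoint from $B$, each of which is a level of a $3$-cycle $\gamma$ with its other two levels in $B$. It suffices to treat one such $C$.

Partition $C$, and let $\gamma_D$ be the piece of $\gamma$ over the cell $D$. For a set $J$ of cells let $\E_J$ be the event that $Z$ misses $B$ and meets exactly the cells in $J$. The events $\bigl(\prod_{D\in J'}\gamma_D\bigr)\E_J$, for all pairs $J'\subset J$, are pairwise disjoint. Indeed, on such an event $Z$ meets $\gamma D$ exactly for $D\in J'$, and meets $D$ exactly for $D\in J\setminus J'$. Hence $\sum_J2^{|J|}\tr[\E_J]\leqslant1$. Refining the partition, we get $\tr\bigl(P(B)[\,|Z\cap C|\geqslant n]\bigr)\leqslant2^{-n}$.
\end{proof}

\begin{Co}\label{U}
Suppose that $M=\pi(H)''$ is a factor, and let $U$ be the union of all $B$ with $P(B)\neq0$. Then $U$ is open and invariant, $Z\cap K$ is almost surely finite for each $K\subset U$, and $\tr\pi(g)=0$ for $g\notin H_U$.
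\end{Co}
\begin{proof}
Invariance follows from Lemma \ref{comb}(3). Let $P(B)\neq0$. Take the supremum of the projections $[\,|Z\cap K|=\infty]$ over all $K$ contained in the union of the orbits meeting $B$. It commutes with $\pi(H)$, and it is orthogonal to $P(B)$ by Lemma \ref{locfin}. So it is zero, and $Z\cap B$ is almost surely finite. Any $K\subset U$ is covered by finitely many such $B$.

If $g\notin H_U$, then by (E) it moves a point $y\notin U$. Choose $B\ni y$ with $gB\cap B=\emptyset$. Then $P(B)=0$, and Lemma \ref{key} applies with $x=1$.
\end{proof}

\section{Extension to partial maps.}
We keep the notation of Section 3. Let $U$ be an open invariant set such that $Z\cap K$ is almost surely finite for all $K\subset U$. A {\it chart} of $s\in S_K$ is a pair $(B,a)$ with $B\subset K$, $a\in A_K$ and $sB^c=aB^c$. In other words, outside $B$ the map $s$ is defined and equals $a$.

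\begin{Prop}\label{Gamma}
There is a unique map $\Gamma:S_U\to N_U$ such that
\begin{equation}\label{chart}
\Gamma(s)=\Gamma(s)P(X\setminus\dom s),\qquad\Gamma(s)P(B)=\pi(a)P(B)
\end{equation}
for all $s$ and all charts $(B,a)$ of $s$. It is a $*$-homomorphism. Moreover, $\Gamma(a)=\pi(a)$ for $a\in A_U$, $\Gamma(B^c)=P(B)$, and $\pi(h)\Gamma(s)\pi(h)^*=\Gamma(hsh^{-1})$ for $h\in H$.
\end{Prop}
\begin{proof}
First we show that
\begin{equation}\label{trivial}
\pi(b)P(D)=P(D)\quad\text{if }D\subset K\text{ and }b\in A_K\text{ is the identity outside }D.
\end{equation}
By Lemma \ref{comb}(4), for every finite $Q\subset K\setminus D$ there is $D'\subset K\setminus Q$ with $b\in A_{D'}$. Then $\pi(b)P(D')=P(D')$. The open events $\{Z\cap D'=\emptyset\}$ cover the event that $Z\cap K$ is finite and misses $D$. So $\sup P(D')\geqslant P(D)$, which proves (\ref{trivial}).

Let $s\in S_K$ and $D=X\setminus\dom s$. By Lemma \ref{comb}(3), each finite subset of $K\setminus D$ is missed by $B$ for some chart $(B,a)$ with $B\subset K$. As before, the supremum of $P(B)$ over these charts is $P(D)$. This gives uniqueness. For two charts, $a^{-1}a'$ is the identity outside $B\cup B'$. So by (\ref{trivial}),
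$$\pi(a)P(B)P(B')=\pi(a')P(B)P(B').$$
The same holds if the charts come from different $K$, since both are charts for the union.

Write $P(D)=\sum_j[\E_j]$, where the events $\E_j$ depend only on $Z\cap K$, are disjoint, and satisfy $\E_j\subset\{Z\cap B_j=\emptyset\}$ for some charts $(B_j,a_j)$. The events $a_j\E_j=s\E_j$ are also disjoint, because $s$ is injective. Therefore $\Gamma(s)=\sum_j\pi(a_j)[\E_j]$ is a partial isometry in $N_K$ with initial projection $P(D)$. It satisfies (\ref{chart}), and
\begin{equation}\label{cov}
\Gamma(s)[\E]\Gamma(s)^*=[s\E]\quad\text{for }\E\subset\{Z\subset\dom s\}.
\end{equation}

Let $s,s'\in S_K$. By (\ref{cov}), the initial projection of $\Gamma(s)\Gamma(s')$ is $[Z\subset\dom ss']$. Given charts $(B,a)$ of $s$ and $(B',a')$ of $s'$, put $B''=B'\cup a'^{-1}B$. Then $(B'',aa')$ is a chart of $ss'$, and
$$\Gamma(s)\Gamma(s')P(B'')=\pi(aa')P(B'').$$
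Each finite subset of $K\cap\dom ss'$ is missed by some such $B''$. Hence $\Gamma(s)\Gamma(s')=\Gamma(ss')$.

The charts $(\emptyset,a)$ and $(B,e)$ give $\Gamma(a)=\pi(a)$ and $\Gamma(B^c)=P(B)$. Now $\Gamma(s^{-1})\Gamma(s)=P(D)$, and the initial projection of $\Gamma(s^{-1})$ is the final projection of $\Gamma(s)$. So $\Gamma(s^{-1})=\Gamma(s)^*$. Equivariance follows from uniqueness.
\end{proof}

The construction uses only $\pi|_{A_U}$. So it can also be applied to a representation of $A_U$, with $X$ replaced by $U$.

\begin{Lm}\label{recover}
Let $\Phi$ be given by (\ref{Phi}), and suppose that $\tr\circ\pi=\Phi$ on $A_U$. Then $Z\cap K$ is almost surely finite for all $K\subset U$, and $\tr\circ\,\Gamma=\Phi$ on $S_U$.
\end{Lm}
\begin{proof}
The pair $(N_U,\tr)$ is determined by $\Phi|_{A_U}$. So we may assume that $\pi|_{A_U}$ is the restriction of the GNS representation $\Gamma'$ of the character $\Phi$ on $S_U$. Since $aB^c=B^c$ for $a\in A_B$, we have $\Gamma'(B^c)\leqslant P(B)$.

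Let $\Delta$ be the group of a castle on $B$ of height $m\geqslant3$. For $g\in\Delta$ and any trace $t$, the number $t(g-B^c)$ is the trace of the union of the levels fixed by $g$. Each level is fixed by at most $|\Delta|/m$ elements. By (\ref{lip}),
$$\tr P(B)\leqslant\frac1{|\Delta|}\sum_{g\in\Delta}\Phi(g)\leqslant\Phi(B^c)+\frac{\Psi(B)}m.$$
Hence $P(B)=\Gamma'(B^c)$. By (\ref{lip}) again, $1-\tr P(C)\leqslant\Psi(C)$. Summing over partitions of $K$ shows that the expectation of $|Z\cap K|$ is at most $\Psi(K)$. Finally, $\Gamma'$ satisfies (\ref{chart}), so $\Gamma'=\Gamma$.
\end{proof}

\begin{Prop}\label{local}
Let $K\subset U$. On $S_K$ the function $\tr\circ\,\Gamma$ is a pointwise limit of convex combinations of functions $s\mapsto t_1(s)\cdots t_n(s)$, where $n\geqslant0$ and the $t_i$ are tracial states on $\C_K$.
\end{Prop}
\begin{proof}
Identify $s\in S_K$ with $s|_K\in\G$. Put $e_n=[\,|Z\cap K|=n]$, so that $\sum e_n=1$ and $\Gamma(s)e_0=e_0$. Fix $n\geqslant1$ and write $\mathcal D=\C_K^{\otimes n}$. We will construct a positive trace $\varphi$ on $\mathcal D$ with
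\begin{equation}\label{tensor}
\varphi(s^{\otimes n})=n!\,\tr(\Gamma(s)e_n).
\end{equation}
This suffices, by the Krein--Milman theorem, because an extremal tracial state on $\mathcal D$ is a product state. Indeed, it generates a finite factor, in which the $n$ copies of $\C_K$ generate commuting subfactors.

{\it Step 1: the trace $\varphi$.} A {\it box} is a projection $W=W_1\otimes\cdots\otimes W_n\in\mathcal D$, where the $W_i\subset K$ are pairwise disjoint compact open sets. Let $E(W)$ be the projection of the event that $Z\cap K$ consists of $n$ points, one in each $W_i$. Let $V,W$ be boxes, and let $v_i\in\G$ map $D_i\subset W_i$ into $V_i$. Put
$$\Theta(v_1\otimes\cdots\otimes v_n)=\Gamma(v_1\sqcup\cdots\sqcup v_n)\,E(D_1\otimes\cdots\otimes D_n).$$
If $s'$ is a restriction of $s$, then $\Gamma(s')=\Gamma(s)[Z\cap K\subset\dom s']$. Hence $\Theta$ is additive in each $v_i$, and extends linearly to $V\mathcal DW$. Its values do not depend on the choice of $V$ and $W$. Proposition \ref{Gamma} and (\ref{cov}) give
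$$\Theta(x)^*=\Theta(x^*),\qquad\Theta(x)\Theta(y)=\Theta(xy)\qquad(x\in V\mathcal DW,\ y\in W\mathcal DW')$$
for boxes $V,W,W'$.

By (R), the coordinates of any point of $K^n$ can be moved by $\G$ to $n$ distinct points of $K$. By compactness there are finitely many elements $u=u_1\otimes\cdots\otimes u_n$, $u_i\in\G$, such that $\sum_uu^*u=1$ and each $uu^*$ is a box. Define
$$\varphi(x)=\sum_u\tr\Theta(uxu^*).$$
Then $\varphi(xy)=\sum_{u,w}\tr\bigl(\Theta(uxw^*)\Theta(wyu^*)\bigr)$, where $w$ runs over the same family. So $\varphi$ is tracial and positive. If $W$ is a box and $x\in W\mathcal DW$, then
\begin{equation}\label{box}
\varphi(x)=\sum_u\tr\bigl(\Theta(ux)\Theta(Wu^*)\bigr)=\sum_u\tr\Theta(Wu^*ux)=\tr\Theta(x).
\end{equation}

{\it Step 2: the contribution of a box.} We claim that $\tr\Theta(v_1\otimes\cdots\otimes v_n)=0$ if some $v_j$ has disjoint domain and range. By additivity, compactness and Lemma \ref{comb}(3), we may assume that $v_1\sqcup\cdots\sqcup v_n$ is the restriction of some $a\in A_K$. Then the operator in question is $\pi(a)E(D)$, where $D=D_1\otimes\cdots\otimes D_n$. The projection $E(D)$ commutes with $N_{D_j}$ and is orthogonal to $P(D_j)$. So the claim follows from Lemma \ref{key}.

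For a box $W$ and $s\in S_K$, sort the configurations according to where $s$ sends their points. This gives
$$E(W)\Gamma(s)E(W)=\sum_{\sigma\in\Sym(n)}\Theta\Bigl(\bigotimes_iW_{\sigma(i)}sW_i\Bigr).$$
By the claim, only $\sigma=\mathrm{id}$ contributes to the trace. With (\ref{box}) we obtain
\begin{equation}\label{onebox}
\varphi(Ws^{\otimes n}W)=\tr(\Gamma(s)E(W)).
\end{equation}

{\it Step 3: the diagonals.} Take a partition of $K$ that refines the levels of a castle of height $m$. Then $\varphi(s^{\otimes n})=\sum_W\varphi(Ws^{\otimes n}W)$, where $W$ runs over all tensor products of $n$ cells. If $C,C'$ are levels of one tower, the trace property gives $\varphi(C\otimes C\otimes1)=\varphi(C\otimes C'\otimes1)$. So the sum of $\varphi(C\otimes C\otimes1)$ over all levels is at most $\varphi(1)/m$. The same holds for any other pair of positions. Since $|\varphi(Ws^{\otimes n}W)|\leqslant\varphi(W)$, the terms with a repeated cell contribute at most $\binom n2\varphi(1)/m$ in absolute value.

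The remaining $W$ are boxes, and $\sum_WE(W)$ increases to $n!\,e_n$ as the partition is refined. Summing (\ref{onebox}) and passing to the limit proves (\ref{tensor}).
\end{proof}

\section{Proofs of the classification theorems.}
In the next proposition $\pi$ is the GNS representation of an indecomposable character on $H$, and $U$ is the set from Corollary \ref{U}.

\begin{Prop}\label{limit}
The function $f=\tr\circ\,\Gamma$ on $S_U$ has the form (\ref{Phi}) for an admissible system.
\end{Prop}
\begin{proof}
{\it Step 1: approximation by finite products.} Let $\mathcal T$ be the compact convex set of $H$-invariant characters on $S_U$. An element of $\mathcal T$ dominated by a multiple of $f$ has the form $\tr(z\Gamma(\cdot))$ for a unique central $z\in N_U$. By invariance, $z$ commutes with $\pi(H)$, so it is a scalar. Thus $f$ is an extreme point of $\mathcal T$.

Consider the compact space of all functions from $S_U$ to the closed unit disc. Let $\Omega_K$ be the closure of the set of functions which, for some $L$ with $K\subset L\subset U$, agree on $S_L$ with a finite product of tracial states of $\C_L$. These sets decrease as $K$ grows. Their intersection $\Omega$ lies in $\mathcal T$; invariance holds as in Proposition \ref{system}.

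Proposition \ref{local}, applied to all $L\supset K$, shows that $f$ lies in the closed convex hull of $\Omega_K$. So $f$ is the barycenter of a probability measure on $\Omega_K$. A cluster point of these measures is supported on $\Omega$ and has barycenter $f$. Since $f$ is extreme, $f\in\Omega$. Hence there are a net of sets $L_\alpha$ exhausting $U$ and finite families $(t_{\alpha,j})_{j\in I_\alpha}$ of tracial states on $\C_{L_\alpha}$, such that
$$f(s)=\lim_\alpha\prod_{j\in I_\alpha}\bigl(1-t_{\alpha,j}(1-s)\bigr).$$
We add the zero trace to each family, so that $I_\alpha\neq\emptyset$.

{\it Step 2: the limit.} Put $\Psi_\alpha=\sum_jt_{\alpha,j}$. The product at $s=B^c$ is at most $e^{-\Psi_\alpha(B)}$ and tends to $\tr P(B)$. So $\Psi_\alpha(B)$ is eventually bounded whenever $P(B)\neq0$. By the definition of $U$, the same is true of $\Psi_\alpha(K)$ for every $K\subset U$.

Take limits along an ultrafilter refining the net. Put $\Psi=\lim\Psi_\alpha$, and let $I$ be the ultraproduct of the sets $I_\alpha$. For $i=(i_\alpha)\in I$ put $t_i=\lim t_{\alpha,i_\alpha}$. This is a trace on $\C_U$ of norm at most $1$. Distinct elements of $I$ differ for almost all $\alpha$, so all finite sums of the $t_i$ are dominated by $\Psi$. Hence $\psi=\Psi-\sum_it_i$ is a trace.

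Fix $s\in S_K$ and $\varepsilon>0$. The set $J=\{i\in I:t_i(K)\geqslant\varepsilon\}$ is finite. For almost all $\alpha$, every $j\in I_\alpha$ other than the representatives of the elements of $J$ satisfies $t_{\alpha,j}(K)<2\varepsilon$. Otherwise we could choose offending indices and obtain a further element of $J$. For these $j$ put $z_j=t_{\alpha,j}(1-s)$. Since $|1-z_j|\leqslant1$ and $\operatorname{Re}z_j\geqslant0$,
$$\Bigl|\prod_j(1-z_j)-e^{-\sum_jz_j}\Bigr|\leqslant\sum_j|z_j|^2\leqslant8\varepsilon\Psi_\alpha(K).$$
In the limit,
$$\Bigl|f(s)-e^{-(\Psi-\sum_{i\in J}t_i)(1-s)}\prod_{i\in J}t_i(s)\Bigr|\leqslant8\varepsilon\Psi(K).$$
Let $\varepsilon\to0$ and discard the zero traces $t_i$. We obtain (\ref{Phi}).

{\it Step 3: admissibility.} Suppose some $t_i$ is the midpoint of two distinct traces of norm at most $1$. Substituting them for $t_i$ writes $f$ as the midpoint of two functions (\ref{Phi}) with different total traces. By Proposition \ref{system} these are distinct elements of $\mathcal T$, a contradiction. So $t_i$ is a nonzero extreme point among the traces of norm at most $1$, that is, an extremal tracial state.

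Suppose $\psi\geqslant ct$ for a tracial state $t$ and some $c>0$. The identity
$$e^{-ct(1-s)}=\sum_{n\geqslant0}e^{-c}\frac{c^n}{n!}\,t(s)^n$$
writes $f$ as a mixture of functions (\ref{Phi}) with the distinct total traces $\Psi+(n-c)t$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\it Necessity.} Let $\chi=\tr\circ\pi$ be indecomposable, and take $U$, $\Gamma$ and $\Phi=f$ as above. By Corollary \ref{U}, $\chi$ vanishes outside $H_U$. By Propositions \ref{limit} and \ref{indec}, $N_U$ is a factor.

For $h\in H_U$ put $\kappa(h)=\Gamma(h)^*\pi(h)$. The unitaries $\Gamma(h)$ and $\pi(h)$ induce the same automorphism of $N_U$, so $\kappa(h)$ commutes with $N_U$. It follows that $\kappa$ is a representation of $H_U$. It is trivial on $A_U$, and $\pi(g)\kappa(h)\pi(g)^*=\kappa(ghg^{-1})$ for $g\in H$. Put $\theta=\tr\circ\,\kappa$. Since $N_U$ is a factor,
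$$\chi(h)=\tr(\Gamma(h)\kappa(h))=\Phi(h)\theta(h).$$
An $H$-invariant character dominated by a multiple of $\theta$ is given by a central element of $\kappa(H_U)''$ commuting with $\pi(H)$. Such an element is a scalar, so $\theta$ is extreme.

{\it Sufficiency.} Let $\chi$ be given by (\ref{formula}). It is the extension by zero of an $H$-invariant character on a normal subgroup, so it is a character. Let $\pi$ be its GNS representation and $M=\pi(H)''$.

Suppose $B$ meets $X\setminus U$. For every $m\geqslant3$, the set $B$ contains a tower of height $m$ whose levels meet $X\setminus U$. On the corresponding group $\Alt(m)$ the character $\chi$ is regular, so $\tr P(B)\leqslant2/m!$. Thus $P(B)=0$.

Let $z$ be central in $M$. By (E) and Lemma \ref{key}, $\tr(\pi(g)z)=0$ for all $g\notin H_U$. Since $\chi$ vanishes outside $H_U$, it follows that $z$ equals its conditional expectation onto $\pi(H_U)''$.

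By Lemma \ref{recover}, $\tr\circ\,\Gamma=\Phi$. Let $\pi_\theta$ be the GNS representation of $\theta$. The representations $\pi|_{H_U}$ and $\Gamma\otimes\pi_\theta$ have the same character. The second generates $N_U\mathbin{\bar\otimes}\pi_\theta(H_U)''$, since $A_U$ alone generates $N_U\otimes1$. So we may identify $\pi(H_U)''$ with this tensor product, and then $\kappa=1\otimes\pi_\theta$. By Proposition \ref{indec}, $N_U$ is a factor. Hence $z$ is an $H$-invariant central element of $1\otimes\pi_\theta(H_U)''$. Extremality of $\theta$ makes it a scalar, and $\chi$ is indecomposable.

{\it Uniqueness.} By Lemma \ref{comb}(1), each point of $U$ has a neighborhood $B\subset U$ with $\Psi(B)<1$. For this $B$ we have $\tr P(B)=\Phi(B^c)\geqslant1-\Psi(B)>0$. Together with the above, this shows that $U$ is the union of all $B$ with $P(B)\neq0$. So $\chi$ determines $U$, then $\Phi=\tr\circ\,\Gamma$ and $\theta=\tr\circ\,\kappa$. The system is determined by Proposition \ref{system}.
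\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
A point isolated in its dense orbit would be isolated in $X$. By minimality $X$ would then be discrete, hence finite. So (R) holds. The only open invariant sets are $\emptyset$ and $X$, so (E) holds as well. The case $U=\emptyset$ gives the regular character. If $U=X$, all traces are bounded, so $\psi=0$ and $|I|=\Psi(X)<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{measures}]
The values of a tracial state $t$ on compact open sets define an invariant Radon probability measure $\mu$. Given $v\in\G$, cover $\partial\Fix(v)$ by $B$ with $\mu(B)<\varepsilon$. The set $\dom v\setminus B$ splits into a compact open set on which $v$ is the identity and finitely many sets $C$ with $vC\cap C=\emptyset$. Hence $|t(v)-\mu(\Fix(v))|\leqslant2\varepsilon$, and so $t(v)=\mu(\Fix(v))$. Conversely, this formula defines a tracial state for each invariant $\mu$. The correspondence is an affine bijection, so it preserves extreme points.

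For an almost finite groupoid, almost every point has trivial isotropy with respect to every invariant measure \cite[Section 6]{Mat12}. So the hypothesis of the corollary holds. For a minimal almost finite groupoid on the Cantor set, $A$ is the commutator subgroup of $F$ \cite[Theorem 2.17]{Mat26}. Thus $H/A$ is abelian, and $\theta$ is a homomorphism to the circle. This is the conjectured form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
$1)$ Let $X$ be the Stone space of the measure algebra, and let $\G$ consist of the partial isomorphisms with graph in $R$. Then $F=[R]$. Sets of equal measure are $\G$-equivalent. Hence $\G$ is minimal and $\mu$ gives its only invariant probability measure. The non-fixed part of any $v\in\G$ splits into three sets, each moved off itself, so $\Fix(v)$ is clopen in $X$. The group $[R]$ is simple by Eigen's theorem (see \cite{Ei} and \cite[Section 4]{Kec}), so $A=F$. Apply Corollary \ref{measures}.

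$2)$ Let $X$ be the Stone space of the algebra generated by the half-open arcs of the circle. The group of all rotations acts on $X$ freely and minimally, and length gives the only invariant probability measure. The full group is the group of interval exchanges, whose commutator subgroup is simple \cite{Vor}. Each $3$-cycle lies in a perfect finite subgroup, so $A$ is a nontrivial normal subgroup of the commutator subgroup. Hence the two coincide, and Corollary \ref{measures} applies.
\end{proof}

\section{Appendix: towers and $3$-cycles.}
It remains to prove Lemma \ref{comb}. Only (R) is used. For minimal pseudogroups, facts of this kind are familiar from \cite{Nek,MB}.

\begin{proof}[Proof of Lemma \ref{comb}]
$1)$ Suppose that $K'$ carries a castle of height at least $m$, that $D\cap K'=\emptyset$, and that $v\in\G$ maps $D$ into $K'$. Then $K'\cup D$ carries such a castle too. Indeed, cut the towers so that $vD$ is a union of levels, and for each such level $C$ add $v^{-1}C$ to its tower.

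By (R) and compactness, $K$ is covered by finitely many towers of height $m$ contained in $K$. We add them one at a time. Cut the new tower so that each level is either inside the part already covered or disjoint from it. A piece with no covered level is added as a new tower. For any other piece, its uncovered levels are attached as in the previous paragraph.

$2)$ Let $\gamma\in A_V$ be a $3$-cycle. Take a castle with heights $m_j\geqslant m$ on one of its levels and transport it by $\gamma$. Then $\gamma\in\prod_j\Alt(3m_j)\subset A_V$. A representation of fixed finite dimension is trivial on this subgroup when $m$ is large.

$3)$ First let $Q=\{x\}$. If $vx\neq x$, use (R) to choose a third point of the orbit in $V$. A tower of small neighborhoods of the three points gives a $3$-cycle agreeing with $v$ near $x$. If $vx=x$, take a $3$-cycle $\gamma\in A_V$ moving $x$, and apply the previous case to $v\gamma^{-1}$ at $\gamma x$.

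In general, let $Q=Q'\sqcup\{x\}$, and let $a\in A_V$ agree with $v$ near $Q'$. Choose $b\in A_{V\setminus vQ'}$ agreeing with $va^{-1}$ near $ax$. Then $ba$ agrees with $v$ near $Q$.

$4)$ By induction we may take $Q=\{x\}$. Let $O$ be the orbit of $x$. We first write
$$a=\gamma_1\cdots\gamma_rb,\qquad b\in A_{V\setminus\{x\}},$$
where each $\gamma_i$ is the identity or a $3$-cycle in $V$, and some point of $O\cap V$ lies outside all their supports.

Start with any factorization of $a$ into $3$-cycles, and modify the factors from left to right. Suppose the open set $V\setminus\bigcup_{i<j}\supp\gamma_i$ meets $O$. By (R) it contains a point $y\in O$ different from $x$, $\gamma_jx$ and $\gamma_j^2x$. Cut $\gamma_j$ as $\gamma_j'\beta$, with $y\notin\supp\gamma_j'$ and $\beta\in A_{V\setminus\{x\}}$. Here $\gamma_j'$ is a small piece containing $x$, or the identity if $x\notin\supp\gamma_j$. Move $\beta$ to the right and absorb it in $b$. This replaces the later factors by conjugates, which are again $3$-cycles in $V$, and leaves the earlier ones unchanged. After $r$ steps we have the required form.

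The element $w=\gamma_1\cdots\gamma_r=ab^{-1}$ is the identity near $x$. By (R) there are distinct points $y,z\in(O\cap V)\setminus\{x\}$ outside all the supports. Take a $3$-cycle $\delta$ with $\delta y=x$, supported in neighborhoods of $x,y,z$ in $V$ on which $w$ is the identity. Then $\delta$ commutes with $w$, so
$$w=\prod_{i=1}^r\delta\gamma_i\delta^{-1}.$$
The support $\delta(\supp\gamma_i)$ of each factor misses $x=\delta y$. Hence $w$, and with it $a$, belongs to $A_{V\setminus\{x\}}$.
\end{proof}

\end{document}
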